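# A short proof that knot Floer homology is nonzero in its next-to-top grading

Claude

*Autonomous unpublished manuscript*

**Abstract.** Baldwin and Vela-Vick proved that the knot Floer homology of a fibered knot of positive genus is nonzero in the next-to-top Alexander grading. We give a short proof using one Heegaard diagram and two $2\times2$ matrices. It uses no contact geometry and never examines the monodromy. The same argument proves Sivek's conjecture that, for every null-homologous knot of positive genus, the next-to-top group is at least as large as the top group.

## 1. Introduction

Let $K$ be a knot in a closed, connected, oriented 3-manifold $Y$, with a connected Seifert surface $\Sigma$ of genus $g$. We work over $\mathbb F=\mathbb Z/2$ and write
$$h_i=\dim\widehat{HFK}(Y,K,[\Sigma],i).$$

**Theorem.** *If $g>0$, then $h_{g-1}\ge h_g$.*

If $\Sigma$ is a fiber, then $h_g=1$ by [OS2, Theorem 1.1]. So we recover the main theorem of [BV] in full.

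**Corollary** (Baldwin–Vela-Vick). *If $K\subset Y$ is a fibered knot with fiber $\Sigma$ of genus $g>0$, then $\widehat{HFK}(Y,K,[\Sigma],g-1)\neq0$.*

### Previous work

The proof in [BV] treats the identity monodromy by a separate computation. Otherwise, after mirroring if necessary, it finds a nonseparating arc that the monodromy sends to the left. This arc gives a generator whose boundary is the Honda–Kazez–Matić contact generator.

One must then know that the contact generator is nonzero in knot Floer homology. In [BV] this is proved with arcslides, holomorphic triangle maps, the surgery exact triangle, and the nonvanishing of the contact invariant of Stein fillable structures. See also Vela-Vick [V] for this step, and Binns–Wan [BW] for an extension of the method to some non-fibered knots. Using much deeper tools, Ni [N2] and Ghiggini–Spano [GS] relate the next-to-top group to the symplectic Floer homology of the monodromy.

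For general knots, the inequality $h_{g-1}\geq h_g$ is Sivek's conjecture. It was posed for $S^3$ in [BV] and is stated for all $Y$ in [BW]. Other known cases include:

- L-space knots [HW];
- over $\mathbb Q$, knots in generalized L-spaces with $b_1\le1$ whose top group lies in a single mod 2 grading [N1];
- knots in $S^3$ of torsion order one [Zh].

The last paper, from November 2026, surveys the known cases and treats the general case as open.

### What is new

Our proof has no case distinctions. It needs no contact structures, right-veering arcs, triangle maps or exact triangles, and it does not evaluate any count of holomorphic discs. Its Floer-theoretic input is the foundational material in Section 2. Fiberedness plays no role, so the general inequality requires no further argument.

The idea is as follows. We draw $\Sigma$ inside a Heegaard surface, with many basepoints on its boundary. A generator in the next-to-bottom grading has exactly one point in $\Sigma$, and the differential moves this point only a short distance. The complex can therefore be twisted by any representation of $\pi_1(\Sigma)$. The inequality follows by choosing a deformation of the trivial representation in which $\partial\Sigma$ fixes no nonzero vector.

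Several ingredients are borrowed. Diagrams containing a Seifert surface, and the resulting grading formula, are standard [J, HP, BV], and [BW] also uses many basepoints. Our finger moves are the usual ones for achieving admissibility. The basepoint maps come from [BL, S, Ze]. Twisting along short paths is an idea from controlled topology [Q]. A pair of intersecting curves on $\Sigma$ is used, in a different way, in [N1].

## 2. Standard facts

A multi-pointed Heegaard diagram for $K$ consists of a Heegaard surface $S$, curve systems $\boldsymbol\alpha,\boldsymbol\beta$, and basepoints $w_1,z_1,\dots,w_m,z_m$, in this order along $K$. The curves bound discs that cut each handlebody into $m$ balls, and $K$ meets each ball in one trivial arc joining two basepoints. Indices are taken mod $m$, and we assume $m\ge2$. The diagram is *admissible* if zero is the only nonnegative periodic domain that vanishes at every $w_k$.

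For an admissible diagram, let $C$ be the vector space generated by $\mathbb T_\alpha\cap\mathbb T_\beta$. Three kinds of maps on $C$ count holomorphic discs of index one:

- $\partial$ counts discs that miss all basepoints;
- $\Phi_j$ counts discs that cover $w_j$ once and miss the other basepoints;
- $\Psi_i$ counts discs that cover $z_i$ once and miss the other basepoints.

The domain $D$ of a holomorphic disc from $\mathbf x$ to $\mathbf y$ is a nonnegative 2-chain in $S$. The part of $\partial D$ lying on $\boldsymbol\alpha$ has boundary $\mathbf y-\mathbf x$.

We use three facts.

**(F1) Symmetry.** We have $h_i=h_{-i}$ [OS1, §3].

**(F2) Extra basepoints.** Up to an overall shift of the Alexander grading,
$$H(C,\partial)\cong\widehat{HFK}(Y,K)\otimes W^{\otimes(m-1)},$$
where $W$ is two-dimensional, with generators in consecutive Alexander gradings. See [MOS, §2], and for general $Y$ see [Ze] or the summary in [BW, §2.1].

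**(F3) Basepoint relations.** The maps $\Phi_j$ and $\Psi_i$ commute with $\partial$, and on $H(C,\partial)$,
$$\Psi_i\Phi_j+\Phi_j\Psi_i=\begin{cases}\mathrm{id}&\text{if } j=i\text{ or }j=i+1,\\0&\text{otherwise.}\end{cases}$$

Indeed, if discs are weighted by variables $U_k,V_k$ recording their multiplicities at $w_k,z_k$, the square of the full differential is $\sum_k(U_kV_k+V_kU_{k+1})$. This is [Ze, Lemma 2.1], which rests on [OS3, Theorem 5.5]. Fact (F3) is read off from the coefficients of $U_j$, $V_i$ and $U_jV_i$, each of which is a finite sum by admissibility.

## 3. The diagram

The theorem is trivial if $h_g=0$, so assume $h_g>0$.

### A spine of $\Sigma$

**Lemma 1.** *There is a graph $\Gamma\subset\Sigma$, meeting $K$ exactly in its vertices $v_1,\dots,v_m$ (in cyclic order), such that:*

1. *$\Gamma$ cuts $\Sigma$ into discs $\Delta_1,\dots,\Delta_m$, where $\Delta_k$ is bounded by the segment of $K$ from $v_{k-1}$ to $v_k$ and at most four edges;*
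2. *every cycle in $\Gamma$ has at least $21$ edges.*

*Proof.* Present $\Sigma$ in the usual way as a polygon with $4g+1$ sides. One side becomes $K$, and the others are glued in pairs to form a wedge of $2g$ loops based on $K$. Subdivide each loop into $21$ edges, which gives (2).

Each new vertex appears twice on the boundary of the polygon, once on each of two paired sides. Mark one of its two copies, alternating between the two sides as you go along the loop. Join the marked points to the side $K$ by disjoint arcs in the polygon.

On each glued side, consecutive marks are two edges apart, and both ends are within two edges of a mark. So the arcs cut the polygon into discs, each meeting $K$ in one segment and having at most four edges. Now drag each new vertex along its arc onto $K$. ∎

Collapsing the discs $\Delta_k$ shows that $\Sigma$ deformation retracts to $\Gamma$. In particular, $\Gamma$ has $2g+m-1$ edges.

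Widen each $v_k$ to a short interval $A_k\subset K$, running from a point $w_k$ to a point $z_k$, and separate the ends of the edges within the interior of $A_k$. The edges become disjoint properly embedded arcs in $\Sigma$. We still call them edges, and we regard their points as points of $\Gamma$. Let $B_k\subset K$ be the interval from $z_{k-1}$ to $w_k$. It lies in the boundary of $\Delta_k$.

### The curves

Cutting $Y$ along $\Sigma$ gives a connected cobordism, relative to the boundary, from $\Sigma$ to $\Sigma$. Decompose it into 1-handles followed by 2-handles, and let $\Sigma'$ be the middle level. Then
$$S=\Sigma\cup_K\Sigma'$$
is a Heegaard surface. Each handlebody is a product $\Sigma\times I$, with $K\times I$ collapsed to $K$, together with 1-handles attached on the side away from $\Sigma$. For a fibered knot no handles are needed, and $S$ is the union of two pages.

Orient $S$ compatibly with $\Sigma$, and take the $\alpha$-handlebody to be the one with oriented boundary $S$. Let $\boldsymbol\alpha$ consist of the curves $\partial(e\times I)$, for all edges $e$, and the belt circles of the 1-handles, whose feet we keep off these curves. The corresponding discs cut the handlebody into the balls $\Delta_k\times I$. The $k$-th component of $S\setminus\boldsymbol\alpha$ contains $B_k$.

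Define $\boldsymbol\beta$ in the same way in the other handlebody, after rotating the arc system in a collar of $K$ so that the $A$-intervals and $B$-intervals exchange roles. Each component of $S\setminus\boldsymbol\beta$ then contains one $A_k$. Pushing the $B_k$ into the $\alpha$-balls and the $A_k$ into the $\beta$-balls shows that this is a multi-pointed diagram for $K$. It has the following property.

**(a)** *The set $\boldsymbol\alpha\cap\Sigma$ is the union of the edges, and $\boldsymbol\beta$ misses every $A_k$.*

We make one modification. In the $k$-th component of $S\setminus\boldsymbol\alpha$, draw an arc in $\Delta_k$ from $w_k$ to each edge of $\Delta_k$. Also draw an arc in $\Sigma'$ from $w_k$ to each side of a belt circle bounding that component. Choose these arcs to be disjoint from each other and from $K$, except at $w_k$. By finger moves, push $\boldsymbol\beta$ along each arc, away from $w_k$ and off its far end. This preserves (a) and achieves the following.

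**(b)** *Each edge, and each $\alpha$-curve, is touched on each side by a region of $S\setminus(\boldsymbol\alpha\cup\boldsymbol\beta)$ containing a $w$-basepoint. On the side of an edge facing $\Delta_k$, this basepoint is $w_k$.*

We use (b) through a simple observation.

**(c)** *Let $D\ge0$ be a domain whose boundary has constant coefficient $c$ along an edge or an $\alpha$-curve. If $D$ vanishes at the two basepoints given by (b), then $c=0$.*

Indeed, $c$ is the multiplicity of $D$ on the left minus its multiplicity on the right. The first vanishes somewhere, so $c\le0$. The second vanishes somewhere, so $c\ge0$.

In particular, a nonnegative periodic domain vanishing at every $w_k$ has no $\alpha$-boundary. It is therefore constant on each component of $S\setminus\boldsymbol\beta$. Each such component contains some $w_k$, so the domain is zero. Thus the diagram is admissible.

### The grading

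Let $\ell(\mathbf x)$ be the number of points of the generator $\mathbf x$ that lie in $\Sigma$. Let $C_n$ be spanned by the generators with $\ell=n$.

Up to an additive constant, $\ell$ is the Alexander grading. To see this, let $\gamma_{\mathbf x}$ be the union of the gradient trajectories through the points of $\mathbf x$. The relative $\mathrm{Spin}^c$ structures of $\mathbf x$ and $\mathbf y$ differ by the Poincaré dual of $\gamma_{\mathbf x}-\gamma_{\mathbf y}$ [OS3, §3]. Each trajectory crosses $S$ once, positively, so the Alexander gradings differ by
$$(\gamma_{\mathbf x}-\gamma_{\mathbf y})\cdot\Sigma=\ell(\mathbf x)-\ell(\mathbf y).$$
As usual, $\partial$ preserves this grading, $\Phi_j$ raises it by one, and $\Psi_i$ lowers it by one.

A generator has at most one point on each edge, so $0\le\ell\le2g+m-1$. Since $h_{-g}=h_g>0$, fact (F2) shows that the homology already spans a range of gradings of this length. Hence $\ell=0$ corresponds to Alexander grading $-g$, tensored with the lower generator of every copy of $W$, and $h_i=0$ for $i<-g$. By (F1) and (F2),
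$$\dim H(C_0)=h_g,\qquad \dim H(C_1)=h_{g-1}+(m-1)h_g. \tag{1}$$
It therefore suffices to prove
$$\dim H(C_1)\ \ge\ m\dim H(C_0). \tag{2}$$

## 4. The maps are short

Give each edge of $\Gamma$ length one. Call a vector space *placed* if it has a basis in which each element $\mathbf x$ is assigned a position $p(\mathbf x)\in\Gamma$. Call a linear map $f$ between placed spaces *short* if $p(\mathbf x)$ and $p(\mathbf y)$ are at distance at most $5$ whenever $\mathbf y$ appears in $f(\mathbf x)$.

Place each generator of $C_1$ at its unique point in $\Sigma$. Let $C_0^k$ be a copy of $C_0$ with every generator placed at $v_k$. The differential of $C_0^k$ is trivially short.

**Lemma 2.** *The maps $\partial\colon C_1\to C_1$, $\ \Phi_j\colon C_0^j\to C_1$ and $\Psi_i\colon C_1\to C_0^i$ are short.*

*Proof.* Let $D\ge0$ be a domain from $\mathbf x$ to $\mathbf y$ counted by one of these maps. Let $\lambda$ be the part of $\partial D$ on $\boldsymbol\alpha\cap\Sigma$, viewed as a 1-chain in $\Gamma$. Then
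$$\partial\lambda=(\mathbf y\cap\Sigma)-(\mathbf x\cap\Sigma)+\sum_k\bigl(n_{z_k}(D)-n_{w_k}(D)\bigr)v_k .$$
Away from the vertices, this holds because $D$ is a domain from $\mathbf x$ to $\mathbf y$. The coefficient of $v_k$ is the sum of the jumps in the multiplicity of $D$ where $A_k$ crosses $\boldsymbol\alpha$. Since $A_k$ misses $\boldsymbol\beta$, these jumps add up to $n_{z_k}(D)-n_{w_k}(D)$.

For each of the three maps, the formula reads $\partial\lambda=p(\mathbf y)-p(\mathbf x)$. So the two positions coincide or are joined by a path in the support of $\lambda$.

Along an edge containing no point of $\mathbf x$ or $\mathbf y$, the coefficient of $\lambda$ is constant. By (c), it is zero unless the edge borders some $\Delta_k$ with $n_{w_k}(D)>0$. Thus $\lambda$ is supported on at most two edges for $\partial$, at most $1+4$ edges for $\Phi_j$, and at most one edge for $\Psi_i$. ∎

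## 5. Twisting

The group $\pi_1(\Gamma,v_m)=\pi_1(\Sigma,v_m)$ is free on generators $a_1,b_1,\dots,a_g,b_g$ with $K=[a_1,b_1]\cdots[a_g,b_g]$. Since $g>0$, we can define a homomorphism $\rho$ to $SL_2(\mathbb F[t])$ by
$$\rho(a_1)=P=\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad \rho(b_1)=Q=\begin{pmatrix}1&0\\t&1\end{pmatrix},$$
sending the other generators to $I$. It is trivial at $t=0$. In characteristic two, $PQ-QP=t^2I$. Therefore
$$\rho(K)-I=(PQ-QP)P^{-1}Q^{-1}\quad\text{is invertible over the field }\mathbb K=\mathbb F(t). \tag{3}$$

Fix a path from $v_m$ to each point of $\Gamma$, taking the constant path for $v_m$ itself. For $p,q\in\Gamma$, choose a shortest path from $p$ to $q$, close it up using the fixed paths, and let $\rho_{p,q}$ be the value of $\rho$ on the resulting loop. Then $\rho_{p,p}=I$, and
$$\rho_{p,q}\,\rho_{q,r}=\rho_{p,r}\qquad\text{if } d(p,q)\le5\text{ and }d(q,r)\le5. \tag{4}$$
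Indeed, the three shortest paths form a loop of length at most $20$, which is null-homotopic by Lemma 1(2).

For the same reason, the shortest path from $v_k$ to $v_{k-1}$ is homotopic to the path along the edges of $\Delta_k$. It is thus homotopic in $\Sigma$ to the segment of $K$ in $\partial\Delta_k$, traversed backwards. Hence
$$\rho_{v_m,v_{m-1}}\cdots\rho_{v_2,v_1}\,\rho_{v_1,v_m}=\rho(K)^{-1}. \tag{5}$$

For a placed space $E$, put $E^\rho=E\otimes_{\mathbb F}\mathbb K^2$, where $\mathbb K^2$ consists of row vectors. For a linear map $f(\mathbf x)=\sum_{\mathbf y} f_{\mathbf x\mathbf y}\,\mathbf y$ between placed spaces, put
$$f^\rho(\mathbf x\otimes u)=\sum_{\mathbf y}f_{\mathbf x\mathbf y}\ \mathbf y\otimes u\,\rho_{p(\mathbf x),p(\mathbf y)}.$$
By (4), we have $(f_2f_1)^\rho=f_2^\rho f_1^\rho$ whenever $f_1$ and $f_2$ are short.

*Proof of the Theorem.* By Lemma 2 and this composition rule, $(C_1^\rho,\partial^\rho)$ is a chain complex, and $\Phi_j^\rho$ and $\Psi_i^\rho$ are chain maps. Moreover,
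$$\Psi_i^\rho\Phi_j^\rho(\mathbf x\otimes u)=\Psi_i\Phi_j(\mathbf x)\otimes u\,\rho_{v_j,v_i}.$$
The twisted differential on each $C_0^k$ is just $\partial\otimes\mathrm{id}$, with homology $L=H(C_0)\otimes\mathbb K^2$. Consider the composite
$$L^{m}\xrightarrow{\ \sum_j\Phi_j^\rho\ }H(C_1^\rho)\xrightarrow{\ (\Psi_i^\rho)_i\ }L^{m}.$$
Since $C_{-1}=0$, the term $\Phi_j\Psi_i$ in (F3) vanishes on $C_0$. So the composite is
$$(\xi_i)_i\longmapsto\bigl(\xi_i+\xi_{i+1}\,\rho_{v_{i+1},v_i}\bigr)_i .$$
An element of its kernel satisfies $\xi_i=\xi_{i+1}\rho_{v_{i+1},v_i}$ for all $i$. Going once around $K$ and using (5) gives $\xi_m=\xi_m\rho(K)^{-1}$. By (3), $\xi_m=0$, and then every $\xi_i$ is zero. The composite is therefore injective, and
$$\dim_{\mathbb K}H(C_1^\rho)\ \ge\ 2m\dim H(C_0).$$

On the other hand, $\partial^\rho$ is a matrix over $\mathbb F[t]$ that becomes two copies of $\partial$ at $t=0$. Setting $t=0$ cannot increase the rank of a matrix, so it cannot decrease the dimension of the homology. Hence
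$$2\dim H(C_1)\ \ge\ \dim_{\mathbb K}H(C_1^\rho).$$
These two inequalities prove (2). By (1), $h_{g-1}\ge h_g$. ∎

## References

- **[BL]** J. A. Baldwin and A. S. Levine, *A combinatorial spanning tree model for knot Floer homology*, Adv. Math. 231 (2012).
- **[BV]** J. A. Baldwin and D. S. Vela-Vick, *A note on the knot Floer homology of fibered knots*, Algebr. Geom. Topol. 18 (2018), 3669–3690.
- **[BW]** F. Binns and S. Wan, *The next-to-top term of the knot Floer homology of some non-fibered knots*, arXiv:2608.03900.
- **[GS]** P. Ghiggini and G. Spano, *Knot Floer homology of fibred knots and Floer homology of surface diffeomorphisms*, arXiv:2201.12411.
- **[HP]** M. Hedden and O. Plamenevskaya, *Dehn surgery, rational open books and knot Floer homology*, Algebr. Geom. Topol. 13 (2013).
- **[HW]** M. Hedden and L. Watson, *On the geography and botany of knot Floer homology*, Selecta Math. 24 (2018), 997–1037.
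- **[J]** A. Juhász, *Floer homology and surface decompositions*, Geom. Topol. 12 (2008).
- **[MOS]** C. Manolescu, P. Ozsváth and S. Sarkar, *A combinatorial description of knot Floer homology*, Ann. of Math. 169 (2009).
- **[N1]** Y. Ni, *The next-to-top term in knot Floer homology*, Quantum Topol. 13 (2022), 579–591.
- **[N2]** Y. Ni, *Knot Floer homology and fixed points*, arXiv:2201.10546.
- **[OS1]** P. Ozsváth and Z. Szabó, *Holomorphic disks and knot invariants*, Adv. Math. 186 (2004), 58–116.
- **[OS2]** P. Ozsváth and Z. Szabó, *Heegaard Floer homology and contact structures*, Duke Math. J. 129 (2005).
- **[OS3]** P. Ozsváth and Z. Szabó, *Holomorphic disks, link invariants and the multi-variable Alexander polynomial*, Algebr. Geom. Topol. 8 (2008).
- **[Q]** F. Quinn, *Ends of maps, I*, Ann. of Math. 110 (1979).
- **[S]** S. Sarkar, *Moving basepoints and the induced automorphisms of link Floer homology*, Algebr. Geom. Topol. 15 (2015).
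- **[V]** D. S. Vela-Vick, *On the transverse invariant for bindings of open books*, J. Differential Geom. 88 (2011).
- **[Ze]** I. Zemke, *Quasistabilization and basepoint moving maps in link Floer homology*, Algebr. Geom. Topol. 17 (2017); arXiv:1604.04316.
- **[Zh]** K. Zhu, *Torsion order and the next-to-top term of knot Floer homology*, arXiv:2611.24539.
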